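\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\IG}{\mathrm{IG}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Aut}{\mathrm{Aut}}
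\newcommand{\pair}[2]{\langle\!\langle #1,#2\rangle\!\rangle}

\begin{document}

\title[Rational curves and one-third pinching]{Holomorphic sectional curvature, rational curves and one-third pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact K\"ahler $n$-fold whose holomorphic sectional curvature satisfies $1/3<H\le 1$ is biholomorphic to a Hermitian symmetric space of rank at most two, to a symplectic Grassmannian $\IG(2,2k)$, or to $F_4/P_4$. The last two cases cannot occur if $3/8<H\le 1$. Thus the next pinching threshold below $1/2$, asked for by Yang--Zheng and Cao--Yang, is exactly $1/3$ for $n=3$ and for all $n\ge 4$ with $n\not\equiv 3 \pmod 4$. In the other dimensions it lies between $1/3$ and $3/8$. The proof uses a recent homogeneity criterion of Jiang and Li, and a new sharp inequality between bisectional curvature and the degrees of two incident rational curves.
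\end{abstract}

\maketitle

\section{Introduction}

This paper studies compact K\"ahler manifolds whose holomorphic sectional curvature $H$ is positive and pinched by a constant below $1/2$. A compact K\"ahler manifold with $H>0$ is simply connected (\cite{Tsu57}), projective and rationally connected (\cite{Yan18}). There are many such manifolds, including all rational surfaces (\cite{Zha26}), and a pinching condition should single out the simplest ones.

We call a K\"ahler metric \emph{$\delta$-pinched} if $\delta c\le H\le c$ for some constant $c>0$. A compact Hermitian symmetric space of rank $r$ has a $1/r$-pinched metric (see \cite{CY17}). Bishop and Goldberg \cite{BG65} showed that $\delta>1/2$ forces $b_2=1$. Yang and Zheng \cite{YZ19} showed that a $1/2$-pinched manifold is biholomorphic to a Hermitian symmetric space of rank at most two, that is, to one of
\begin{equation}\label{list}
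\P^n,\quad \P^k\times\P^{n-k},\quad Q^n,\quad \Gr(2,m),\quad D_5/P_5,\quad E_6/P_1 .
\end{equation}
By a compactness argument for the K\"ahler--Ricci flow, Cao and Yang \cite{CY17} obtained the same conclusion for $\delta=1/2-\varepsilon(n)$, where $\varepsilon(n)>0$ is ineffective and depends on the dimension. Both papers raise the following problem (\cite[end of Section~2]{YZ19}, \cite[Section~1]{CY17}).

\begin{problem}[Yang--Zheng, Cao--Yang]\label{prob}
Find the next threshold below $1/2$, if there is one, for the holomorphic pinching constant, and characterize the corresponding K\"ahler manifolds.
\end{problem}

For $n\ge3$ the product $\P^1\times\P^1\times\P^{n-2}$ is $1/3$-pinched, so the threshold cannot be smaller than $1/3$. Let $\IG(2,2k)$ be the Grassmannian of isotropic planes in a symplectic space $\C^{2k}$. Our first result is the following.

\begin{theorem}\label{A}
Let $(X,\omega)$ be a compact K\"ahler manifold with $1/3<H\le 1$. Then $X$ is biholomorphic to a manifold in \eqref{list}, to $\IG(2,2k)$ with $k\ge 3$, or to $F_4/P_4$. In particular $b_2(X)\le2$, with equality only for a product of two projective spaces.
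\end{theorem}

The manifolds $\IG(2,2k)$ and $F_4/P_4$ have dimensions $4k-5$ and $15$. In all other dimensions $n\ge 3$ the threshold is therefore exactly $1/3$.

\begin{corollary}\label{cor}
Let $X$ be a compact complex manifold of dimension $n$, where $n=3$ or $n\not\equiv3\pmod 4$. The following are equivalent:
\begin{enumerate}
\item $X$ has a $\delta$-pinched K\"ahler metric for some $\delta>1/3$;
\item $X$ has a $1/2$-pinched K\"ahler metric;
\item $X$ is biholomorphic to a manifold in \eqref{list}.
\end{enumerate}
\end{corollary}

We do not know whether the two extra cases in Theorem \ref{A} occur. Our second result removes them under a slightly stronger hypothesis, which is still independent of the dimension.

\begin{theorem}\label{B}
A compact K\"ahler manifold of any dimension with $3/8<H\le 1$ is biholomorphic to a manifold in \eqref{list}.
\end{theorem}

Below $1/2$ the pinching condition no longer makes the bisectional curvature nonnegative, and we work with rational curves in place of the K\"ahler--Ricci flow. Write $\deg C=\frac1{2\pi}\int_C\omega$. A \emph{beautiful family} is a proper covering component of the normalized space of rational curves, all of whose members are free. The main analytic step is the next inequality. Here $R$ is normalized so that the Fubini--Study metric with lines of degree one has $H=2$.

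\begin{theorem}\label{C}
Let $X$ be a projective manifold with a K\"ahler metric such that $R(v,\bar v,w,\bar w)\ge -b|v|^2|w|^2$ for a constant $b>0$. Let $\cM$ be a beautiful family of smooth rational curves of degree $a$, all tangent to a holomorphic subbundle $\cD\subset T_X$. Let $\Gamma\subset X$ be a smooth rational curve, and let
$$\lambda:\cD|_\Gamma\to\cO_{\P^1}(d),\qquad d<0,$$
be a homomorphism which, at some point of $\Gamma$, is nonzero on the tangent line of a member of $\cM$. Then
$$b\,(a+\deg\Gamma)\ge 1 .$$
\end{theorem}

Equality holds on the flag threefold (Remark \ref{sharp}).

\begin{remark}
Theorems \ref{A} and \ref{B} rely on a theorem from the recent preprint of Jiang and Li \cite{JL26}, stated below as Theorem \ref{JL}. It is used once, in Proposition \ref{tower}, to recognize the fibres of certain smooth morphisms. Theorem \ref{C} does not depend on it.
\end{remark}

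\begin{remark}
For surfaces, Wang \cite{Wan26} recently found the sharp threshold $1/9$, even for pointwise pinching. That argument uses rational curves of negative total normal degree and, as noted there, gives no classification in higher dimensions. Theorem \ref{C} is a quantitative counterpart of Mok's idea \cite{Mok88} that nonnegative bisectional curvature makes the tangent directions of minimal rational curves parallel.
\end{remark}

Section \ref{back} collects the curvature identities and the algebraic geometry that we need. Section \ref{deg} bounds degrees of curves and multiplicities of divisors. Theorem \ref{C} is proved in Section \ref{ineq}. In Section \ref{fib} we write a pinched manifold as a tower of homogeneous fibrations, and in Section \ref{main} we prove Theorems \ref{A} and \ref{B}. Section \ref{open} lists what remains open.

\section{Background material}\label{back}

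All manifolds are connected, and $\P(V)$ is the space of lines in $V$. For $\omega=\sqrt{-1}\,g_{i\bar j}dz^i\wedge d\bar z^j$ we denote by $R$ the Chern curvature tensor, and we put $H(v)=R(v,\bar v,v,\bar v)/|v|^4$ and $\alpha=[\omega]/2\pi$. Thus $\deg C=\alpha\cdot C$. A $\delta$-pinched metric will always be scaled so that
\begin{equation}\label{pinch}
2\delta\le H\le 2 .
\end{equation}
The first lemma is an instance of Berger's averaging method \cite{Ber60}.

\begin{lemma}\label{berger}
Assume \eqref{pinch}, and let $x\in X$.
\begin{enumerate}
\item $R(v,\bar v,w,\bar w)\ge 2\delta-1$ for all unit vectors $v,w\in T_xX$.
\item $|\operatorname{Re}R(v,\bar w,v,\bar w)|\le 2-2\delta$ for orthonormal $v,w$.
\item Let $e_1,\dots,e_n$ be a unitary basis and let $p_1,\dots,p_n\ge0$. Suppose that at least $m\ge1$ of the $p_l$ are equal to $1$. Then for some $k$,
$$\sum_l p_l\,R(e_k,\bar e_k,e_l,\bar e_l)\ge\delta(m+1).$$
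\end{enumerate}
\end{lemma}

\begin{proof}
Put $u_\theta=v+e^{\sqrt{-1}\theta}w$. The mean over $\theta$ of $R(u_\theta,\bar u_\theta,u_\theta,\bar u_\theta)$ is $H(v)+H(w)+4R(v,\bar v,w,\bar w)$, and the mean of $|u_\theta|^4$ is at least $4$. This gives (1). Part (2) follows from
$$2\operatorname{Re}R(v,\bar w,v,\bar w)=H(u_0)+H(u_\pi)-H(u_{\pi/2})-H(u_{-\pi/2}).$$
For (3), let $u=\sum\sqrt{p_l}\,g_le_l$ with independent standard complex Gaussians $g_l$. Taking expectations in $R(u,\bar u,u,\bar u)\ge2\delta|u|^4$ gives
$$\sum_{k,l}p_kp_l\,R(e_k,\bar e_k,e_l,\bar e_l)\ge\delta\Big(S^2+\sum_l p_l^2\Big)\ge\delta(S^2+m),\qquad S=\sum_l p_l .$$
Since $S\ge m\ge1$, we have $S^2+m\ge(m+1)S$.
\end{proof}

A morphism $f:\P^1\to Y$ to a projective manifold is \emph{free} if $f^*T_Y$ is globally generated. If $\cM$ is a beautiful family on $Y$, then $\cM$ is smooth, the universal family $\cU\to\cM$ is a smooth $\P^1$-fibration, and the evaluation $\cU\to Y$ is smooth and proper (\cite[Chapter II]{Kol96}).

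\begin{theorem}[{Jiang--Li \cite[Theorem 35.2]{JL26}}]\label{JL}
A smooth complex projective variety of Picard number one that admits a beautiful family is a rational homogeneous space.
\end{theorem}

Statements like the next one are well known; compare \cite{BCD07,KW20} and \cite[Lemma 36.1]{JL26}. We prove the form that we use.

\begin{lemma}\label{quot}
Let $\cM_1,\dots,\cM_k$ be beautiful families on a rationally connected projective manifold $Y$. There is a smooth morphism $p:Y\to Y'$ onto a projective manifold whose fibres $F$ are the classes of points joined by chains of members of these families. The map $H_2(F,\R)\to H_2(Y,\R)$ is an isomorphism onto the span of the classes of the $\cM_i$, and $p^*H^2(Y',\R)$ is the annihilator of this span.
\end{lemma}

\begin{proof}
Since $Y$ is simply connected, the evaluations $\cU_i\to Y$ have connected fibres. Let $Z_j$ be the space of chains obtained by taking the fibre product over $Y$ of the spaces $\cU_i\times_{\cM_i}\cU_i$, with $i$ running $j$ times through $1,\dots,k$. The end point maps $s,t:Z_j\to Y$ are smooth and proper with connected fibres. So the sets $V_j(y)=t(s^{-1}(y))$ are irreducible, and they increase with $j$. The dimension of $V_j(y)$ is the largest $d$ for which $t^*A^d$ is nonzero on $s^{-1}(y)$, where $A$ is an ample class. Hence it does not depend on $y$. For $j$ large, $V_j(y)$ is therefore the whole class $V(y)$ of $y$, and all classes have the same dimension $f$.

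Choose $z\in s^{-1}(y)$ at which $t|_{s^{-1}(y)}$ has rank $f$. Apply $dt$ to $\ker ds$ along a local section of $t$ through $z$. This gives $f$ pointwise independent holomorphic vector fields near $t(z)$ which are tangent to the classes. Any $y'\in V(y)$ is joined to $t(z)$ by a chain $z'\in Z_j$. A submanifold through $z'$ complementary to the fibres of both $s$ and $t$ defines a local biholomorphism which takes $t(z)$ to $y'$ and preserves each class. So such vector fields exist near every point of $Y$. Their flows preserve each class and its singular locus. Hence the classes are smooth, and they are the leaves of a regular foliation.

The leaves are compact and rationally connected, so they are simply connected. By Reeb stability they are the fibres of a proper submersion $p:Y\to Y'$. The fibre integral of the $(f+1)$-st power of a Hodge form is a Hodge form, so $Y'$ is projective. The space $H_2(F,\R)$ is spanned by curves, and its image is spanned by the classes of the $\cM_i$ by \cite[IV.3.13.3]{Kol96}. The remaining assertions follow from the degeneration of the Leray spectral sequence, since $Y'$ is simply connected.
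\end{proof}

Let $F$ be a rational homogeneous space of Picard number one. The ample generator of its Picard group embeds it in a projective space $\P(V)$, and $F$ is connected by chains of lines. The identity component of $\Aut(F)$ is semisimple, and $F$ is locally rigid (\cite{Bot57}). A smooth projective morphism all of whose fibres are of this kind is thus a holomorphic fibre bundle. We call it a \emph{homogeneous fibration}.

\begin{lemma}\label{bundle}
Let $p:Y\to Y'$ be a homogeneous fibration with fibre $F\subset\P(V)$ of dimension $f$.
\begin{enumerate}
\item $p_*(K_{Y/Y'}^{f+1})=0$ in $H^2(Y',\Q)$.
\item For each $g:\P^1\to Y'$ there is a one-parameter subgroup of $\Aut(F)$, with weight decomposition $V=\bigoplus_{d\le0}V_d$ and $V_0\ne0$, such that $g^*Y$ is the associated $F$-bundle in $\P(\mathcal V)$, where $\mathcal V=\bigoplus V_d\otimes\cO(d)$.
\item The set $Z=F\cap\P(V_0)$ is nonempty, and each of its points defines a section of $g^*Y$. These sections have minimal degree for every relatively ample class. Along each of them $T_{Y/Y'}$ is a subbundle of $\mathcal V/\cO$, so it has degree at most $0$.
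\end{enumerate}
\end{lemma}

\begin{proof}
The class in (1) is a characteristic class, and $H^2(B\Aut(F),\Q)=0$. Part (2) is Grothendieck's theorem on principal bundles over $\P^1$ (\cite{Gro57}), with the weights shifted so that the largest is zero. Since $F$ spans $\P(V)$, a general point of $F$ flows to a point of $Z$. Sections of $\P(\mathcal V)$ are line subbundles of $\mathcal V$. Those defined by $Z$ are trivial, so they have the largest possible degree. This proves (3).
\end{proof}

\section{Degrees and multiplicities on pinched manifolds}\label{deg}

In this section $(X,\omega)$ is a compact K\"ahler manifold satisfying \eqref{pinch} with $1/3<\delta<1/2$. We put
$$b=1-2\delta\in(0,1/3).$$

\begin{lemma}\label{free}
Every nonconstant morphism $f:\P^1\to X$ has degree at least $1$. If its degree is at most $3$, then it is free.
\end{lemma}

\begin{proof}
The saturation of $df(T_{\P^1})$ in $f^*T_X$ has degree at least $2$, and its curvature is at most $2f^*\omega$. This proves the first claim. By Lemma \ref{berger}(1), a quotient line bundle of $f^*T_X$ has curvature at least $-bf^*\omega$. If $f$ has degree at most $3$, such a quotient has degree at least $-3b>-1$.
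\end{proof}

Fix a point $x\in X$. For $\beta\in H^2(X,\R)$ let $\mu(\beta)$ be the supremum of the multiplicities at $x$ of effective $\R$-divisors of class $\beta$. The function $\mu$ is homogeneous and superadditive. The next lemma is the compact form of the argument in G.~Liu's three circle theorem \cite{Liu16}.

\begin{lemma}\label{mult}
We have $\mu(\alpha)\le1/\delta<3$.
\end{lemma}

\begin{proof}
Suppose that an effective $\R$-divisor $\Delta$ of class $\alpha$ has multiplicity $\nu>1/\delta$ at $x$. Choose $\nu'<\nu$ and $0<\kappa<\sqrt{2\delta}$ with $\nu'\kappa^2/2>1$. There is a function $\varphi$ with logarithmic poles along $\Delta$ such that $\ddb\varphi=-\omega$ off $\Delta$. Near $x$ it satisfies $\varphi\le\nu\log r^2+O(1)$, where $r$ is the distance from $x$.

Along a minimizing unit speed geodesic $\gamma$ from $x$, the field $J\gamma'$ is parallel. The second variation formula gives $r\le\pi/\sqrt{2\delta}<\pi/\kappa$ and
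$$\operatorname{Hess}r\,(J\gamma',J\gamma')\le\kappa\cot\kappa r,\qquad \operatorname{Hess}r\,(\gamma',\gamma')=0 .$$
At cut points we use Calabi's upper barriers for $r$. The function $\chi(r)=\log\sin^2(\kappa r/2)$ is increasing, and $\chi''+\kappa\cot(\kappa r)\chi'=-\kappa^2$. For the unit vector $e=(\gamma'-\sqrt{-1}J\gamma')/\sqrt2$ we get, off $\Delta$ and in the barrier sense,
$$\big(\varphi-\nu'\chi(r)\big)_{e\bar e}\ge-1+\nu'\kappa^2/2>0 .$$
But $\varphi-\nu'\chi(r)$ tends to $-\infty$ along $\Delta$, including at $x$. So it attains a maximum off $\Delta$, which is a contradiction.
\end{proof}

\section{A sharp inequality for bisectional curvature}\label{ineq}

In this section we prove Theorem \ref{C}. We may assume that $m:=ab<1$, and we put $s=1-m\in(0,1)$.

Let $\cH$ be the space of parametrizations $f:\P^1\to X$ of members of $\cM$, and let $\zeta$ be the coordinate on $\C\subset\P^1$. By freeness, $\cH$ is smooth with tangent space $H^0(\P^1,f^*T_X)$, and $f\mapsto f(0)$ is a submersion. The quotient of $\cH$ by $\Aut(\P^1,0)$ is the compact manifold $\cU$. For $f\in\cH$ let $u_f$ be the unique smooth function on $\C$ with
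$$\ddb u_f=f^*\omega,\qquad u_f(0)=0,\qquad u_f=a\log|\zeta|^2+O(1)\ \text{ at }\infty .$$
For a bounded smooth function $\phi$ on $\C$ define
$$T(\phi)=\lim_{\varepsilon\to0}\int_{|\zeta|>\varepsilon}\frac{\phi(\zeta)-\phi(0)}{|\zeta|^{2+2s}}\,dA .$$
The limit exists because linear terms integrate to zero on circles and $0<s<1$. Up to a negative factor, $T(\phi)$ is the fractional Laplacian $(-\Delta)^s\phi(0)$. It is bounded in terms of $\sup|\phi|$ and the $C^2$ norm of $\phi$ on the unit disc. If $\phi\ge0$ and $\phi(0)=0$, then $T(\phi)\ge0$. Moreover $T(\phi(c\,\cdot))=|c|^{2s}T(\phi)$ for $c\in\C^*$. Differentiating at $c=1$ gives
\begin{equation}\label{euler}
T(\zeta\,\partial_\zeta\phi)=s\,T(\phi)\qquad\text{for }\phi\in C_c^\infty(\C).
\end{equation}

The next lemma is a limiting form of the Ohsawa--Takegoshi theorem with optimal constant (\cite{OT87,Blo13,GZ15}). We give a direct proof.

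\begin{lemma}\label{ext}
For $f\in\cH$ and $h\in T_{f(0)}X$ there is $\xi\in H^0(\P^1,f^*T_X)$ with
$$\xi(0)=h\qquad\text{and}\qquad T\big(e^{-bu_f}|\xi|^2\big)\le0 .$$
\end{lemma}

\begin{proof}
Give $E=f^*T_X|_\C$ the metric $\langle\cdot,\cdot\rangle=e^{-bu_f}g$, with Chern connection $\nabla$. By the hypothesis on $R$, its curvature $\Theta=[\nabla_\zeta,\nabla_{\bar\zeta}]$ is semipositive. For bounded smooth sections put $\pair xy=T(\langle x,y\rangle)$. On sections vanishing at $0$, this is the inner product of the Hilbert space $\mathcal L=L^2(\C,E,|\zeta|^{-2-2s}dA)$.

Let $D=\zeta\nabla_\zeta$ and $\bar D=\bar\zeta\nabla_{\bar\zeta}$. If $x$ has compact support in $\C$, then \eqref{euler} gives
\begin{equation}\label{adj}
\pair{(s-D)x}{y}=\pair{x}{\bar Dy}.
\end{equation}
Since $[D,\bar D]=|\zeta|^2\Theta$, two applications of \eqref{adj} yield
\begin{equation}\label{boch}
\pair{(s-D)x}{(s-D)x}=\pair{\bar Dx}{\bar Dx}+\pair{x}{|\zeta|^2\Theta x}\ge0 .
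\end{equation}
The sign holds because both integrands on the right are nonnegative and vanish at $0$.

Let $\mathcal K\subset H^0(\P^1,f^*T_X)$ be the space of sections vanishing at $0$. The orthogonal complement of $(s-D)C_c^\infty(\C^*,E)$ in $\mathcal L$ consists of the elements of $\mathcal L$ that are holomorphic on $\C^*$. These extend across $0$ and vanish there. They also extend across $\infty$, where $e^{-bu_f}|\zeta|^{-2-2s}$ is comparable to $|\zeta|^{-4}$. So this complement is $\mathcal K$.

Since $f$ is free, there is a holomorphic section $\xi$ with $\xi(0)=h$. After adding an element of $\mathcal K$, we may assume $\pair\xi{\mathcal K}=0$. Choose $x_0\in C_c^\infty(\C,E)$ with $sx_0(0)=h$. Then $\xi-(s-D)x_0$ lies in $\mathcal L$, and it is orthogonal to $\mathcal K$ by \eqref{adj}. Hence, given $\varepsilon>0$, there is $x\in x_0+C_c^\infty(\C^*,E)$ such that $y=(s-D)x$ satisfies $\pair{\xi-y}{\xi-y}<\varepsilon$. By \eqref{adj} we have $\pair y\xi=0$. Therefore \eqref{boch} gives
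$$\pair\xi\xi\le\pair\xi\xi+\pair yy=\pair{\xi-y}{\xi-y}<\varepsilon .$$
As $\varepsilon$ is arbitrary, $\pair\xi\xi\le0$.
\end{proof}

We now define a smooth function on $\cH$ by
$$I(f)=-T\big(e^{-bu_f}\big).$$
The next lemma says that $I(f)^{1/s}$ behaves like a squared length of $f'(0)$.

\begin{lemma}\label{norm}
We have $I(f)>0$, and $I(f\circ\sigma)=|\sigma'(0)|^{2s}I(f)$ for $\sigma\in\Aut(\P^1,0)$.
\end{lemma}

\begin{proof}
Use the coordinate $w=1/\zeta$, and let $\rho$ be the probability measure $f^*\omega/2\pi a$ on the $w$-plane. Then $u_f=a\int\log(|w-q|^2/|w|^2)\,d\rho(q)$. Changing variables, we find
$$I(f)=\lim_{N\to\infty}\int_{|w|<N}\big(|w|^{-2m}-G(w)\big)\,dA,$$
where $G(w)=\exp\big(-m\int\log|w-q|^2\,d\rho(q)\big)$. By Jensen's inequality,
$$G(w)<G_1(w):=\int|w-q|^{-2m}\,d\rho(q).$$
The integral of $|w-q|^{-2m}$ over $|w|<N$ is largest when $q=0$. Hence $I(f)\ge\int_\C(G_1-G)\,dA>0$.

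The transformation law is clear for $\sigma(\zeta)=c\zeta$. It remains to treat translations of $w$. They translate $G$, so we must show that the integrals of $G$ over $|w|<N$ and over $|w-c|<N$ differ by $o(1)$. We have $G=|w|^{-2m}+O(|w|^{-2m-1})$ at infinity. The two discs differ by a set of area $O(N)$, so the error term contributes $O(N^{-2m})$. The integral of $|w|^{-2m}$ over $|w-c|<N$ is $N^{2-2m}$ times a smooth even function of $c/N$. So it also changes by $O(N^{-2m})$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{C}]
Put $a'=\deg\Gamma$, and give $\cO(d)$ a Hermitian metric with curvature form $(d/a')\,\omega|_\Gamma$. On the manifold $\cH_\Gamma=\{f\in\cH: f(0)\in\Gamma\}$ consider
$$\Psi(f)=\frac{\|\lambda(f'(0))\|^2}{I(f)^{1/s}} .$$
By Lemma \ref{norm}, $\Psi$ descends to a continuous function on a closed subset of $\cU$. By hypothesis it is not identically zero. So it attains a positive maximum at some $f$.

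Let $h$ be a unit tangent vector to $\Gamma$ at $f(0)$, and take $\xi$ from Lemma \ref{ext}. Choose a holomorphic disc $t\mapsto f_t$ in $\cH_\Gamma$ with $f_0=f$ and derivative $\xi$. Put $F(t,\zeta)=f_t(\zeta)$, $\gamma(t)=f_t(0)$ and $U(t,\zeta)=u_{f_t}(\zeta)$. On the product of the disc with $\P^1$, the real $(1,1)$-form
$$F^*\omega-\gamma^*\omega-a\ddb\log(1+|\zeta|^2)$$
is exact, so it has a smooth potential. The restriction of this potential to $\zeta=0$ is harmonic in $t$, and we may subtract it. It follows that $\ddb U=F^*\omega-\gamma^*\omega$ and that the $t$-derivatives of $U$ are bounded in $\zeta$. In particular $U_{t\bar t}=|\xi|^2-1$ at $t=0$, and $U_t$ vanishes at $\zeta=0$. Therefore, at $t=0$,
\begin{align*}
\partial_t\partial_{\bar t}\,I(f_t)
&=b\,T\big(e^{-bu_f}(|\xi|^2-1)\big)-b^2\,T\big(e^{-bu_f}|U_t|^2\big)\\
&\le b\,T\big(e^{-bu_f}|\xi|^2\big)+b\,I(f)\ \le\ b\,I(f).
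\end{align*}
Hence $\partial_t\partial_{\bar t}\log I(f_t)\le b$. On the other hand, $t\mapsto\lambda(f_t'(0))$ is a holomorphic section of $\gamma^*\cO(d)$ which is nonzero at $t=0$. At the maximum we obtain
$$0\ge\partial_t\partial_{\bar t}\log\Psi(f_t)\ge-\frac d{a'}-\frac bs\ge\frac1{a'}-\frac b{1-ab}.$$
This says that $b(a+a')\ge1$.
\end{proof}

\begin{remark}\label{sharp}
Let $X\subset\P^2\times\P^2$ be the flag threefold with the induced metric. It has $1/2\le H\le2$ (\cite{YZ19}), so we may take $b=1/2$. Let $\cM$ be the family of fibres of one projection, let $\cD$ be their tangent bundle, and let $\Gamma$ be a fibre of the other projection. Then $\cD|_\Gamma=\cO(-1)$ and $a=\deg\Gamma=1$. Thus equality holds in Theorem \ref{C}.
\end{remark}

\section{RC-positivity and homogeneous fibrations}\label{fib}

From now on $(X,\omega)$ is as in Section \ref{deg}. By X.~Yang's theorem \cite{Yan18}, $X$ is projective and rationally connected. To find rational curves of small degree we use the maximum principle for RC-positive bundles from the same paper: it is enough to control the curvature in one direction at each point.

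\begin{proposition}\label{tower}
There is a sequence of homogeneous fibrations
$$X=Y_0\xrightarrow{\,p_0\,}Y_1\xrightarrow{\,p_1\,}\cdots\longrightarrow Y_r=\{\mathrm{pt}\}$$
such that every line in a fibre of $p_j$ lifts to a rational curve in $X$ of degree less than $3$.
\end{proposition}

\begin{proof}
Write $n_j=\dim Y_j$ and $K_j=K_{Y_j}$, and omit pull-backs from the notation. We construct $Y_j$ inductively, together with numbers $0<t_0\le\dots\le t_{j-1}<3/(n_j+1)$ and a class
$$\eta_j=\alpha+\sum_{i<j}t_i(K_i-K_{i+1})\in H^2(Y_j,\R),$$
so that the following hold.
\begin{enumerate}
\item[(a)] The class $\eta_j$ is nef, and so is $\eta_j+t_{j-1}K_j$ if $j>0$.
\item[(b)] Every morphism $g:\P^1\to Y_j$ lifts to a morphism to $X$ of degree at most $\eta_j\cdot g_*[\P^1]$.
\end{enumerate}
This is clear for $j=0$. Suppose that $Y_j$ has been constructed and that $n_j>0$. Put $t=3/(n_j+1)$.

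\smallskip\noindent\emph{Step 1. The class $\eta_j+tK_j$ is not nef.}
On $X$ we have
$$\eta_j+tK_j=\alpha+t_0K_0+(t_1-t_0)K_1+\dots+(t-t_{j-1})K_j=\alpha+t\sum_{i\le j}c_iK_i,$$
with $c_i\ge0$ and $\sum c_i=1$. (For $j=0$ this reads $c_0=1$.) Let $\Pi_i$ be the orthogonal projection of $T_X$ onto the orthogonal complement of $T_{X/Y_i}$. Give the pull-back of $T_{Y_i}$ the quotient metric, and let $\Theta_i$ be the curvature form of its determinant. Curvature increases in quotients, so
$$\Theta_i(e,\bar e)\ge\operatorname{tr}\big(\Pi_i\circ R(e,\bar e)\big).$$
The endomorphism $\sum c_i\Pi_i$ is semipositive, and it is the identity on the image of $\Pi_j$, which has dimension $n_j$. Put $\Phi=\omega-t\sum c_i\Theta_i$. By Lemma \ref{berger}(3), at every point there is a unit vector $e$ with
$$\Phi(e,\bar e)\le1-t\delta(n_j+1)=1-3\delta<0 .$$
The form $\Phi$ represents $2\pi(\eta_j+tK_j)$. If this class were nef, there would be a smooth function $\varphi$ with $\Phi+\ddb\varphi>(1-3\delta)\omega$. This is impossible at a maximum point of $\varphi$.

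\smallskip\noindent\emph{Step 2. The next fibration.}
By Mori's cone theorem \cite{Mor82}, the closed cone of curves of $Y_j$ is generated by its $K_j$-nonnegative part and by extremal rational curves $C$ with $0<-K_j\cdot C\le n_j+1$. Since $\eta_j$ is nef, Step 1 gives such a curve with $(\eta_j+tK_j)\cdot C<0$. By (b) and Lemma \ref{free}, every such curve satisfies
$$1\le\eta_j\cdot C<t(n_j+1)=3 .$$
It is the image of a curve of degree less than $3$ in $X$, so these curves have only finitely many classes. Let $t_j<t$ be the least value of $\eta_j\cdot C/(-K_j\cdot C)$ among them. Then $t_j$ is the largest number for which $\eta_j+t_jK_j$ is nef. In particular $t_j\ge t_{j-1}$ if $j>0$.

Take an extremal ray attaining $t_j$, and a rational curve of least degree in this ray. Its deformations form a proper family $\cM$. Each member lifts to a curve of degree less than $3$ in $X$. The lift is free by Lemma \ref{free}, and hence so is the member. Thus $\cM$ is beautiful. Lemma \ref{quot} gives a smooth morphism $p_j:Y_j\to Y_{j+1}$ whose fibres $F$ have Picard number one.

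A member $C\subset F$ is also free in $F$. Indeed, a surjection from the globally generated bundle $T_{Y_j}|_C$ to a trivial bundle splits. The members contained in $F$ form a union of proper components of the space of rational curves of $F$. By Theorem \ref{JL}, $p_j$ is a homogeneous fibration. A line in $F$ has $\eta_j$-degree at most $\eta_j\cdot C<3$, so by (b) it lifts as required.

\smallskip\noindent\emph{Step 3. Properties} (a) \emph{and} (b) \emph{for $j+1$.}
The class $\eta_{j+1}=\eta_j+t_jK_{Y_j/Y_{j+1}}$ vanishes on the fibres, so it comes from $Y_{j+1}$. The class $\eta_{j+1}+t_jK_{j+1}$ pulls back to $\eta_j+t_jK_j$, so it is nef. Let $f=\dim F$. By Lemma \ref{bundle}(1), $p_{j*}(\eta_j^{f+1})$ is a positive multiple of $\eta_{j+1}$. Hence $\eta_{j+1}$ is nef. By Lemma \ref{bundle}(3), any morphism $\P^1\to Y_{j+1}$ has a lift to $Y_j$ whose $\eta_j$-degree is at most its $\eta_{j+1}$-degree. This gives (b) and completes the induction.
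\end{proof}

Fix such a tower. For $0\le i<r$, let $C_i\subset X$ have least degree among all lifts of all lines in the fibres of $p_i$. Put $a_i=\deg C_i$, so that $1\le a_i<3$.

\begin{lemma}\label{basis}
Each $C_i$ belongs to a beautiful family $\cM_i$, and the classes of the $C_i$ form a basis of $H_2(X,\Z)$. Let $L_0,\dots,L_{r-1}$ be the dual basis of line bundles. Then $\mu(L_i)\ge1$, and
\begin{equation}\label{sum}
\sum_i a_i\,\mu(L_i)\le1/\delta<3 .
\end{equation}
In particular $r\le2$.
\end{lemma}

\begin{proof}
Consider a limit of deformations of $C_i$. It is a cycle with rational components, and its image in $Y_i$ has the class of a line in a fibre of $p_i$. So this image is such a line, and one component is a lift of it. By the minimality of $a_i$, this component is the whole cycle. Hence the family of $C_i$ is proper, and it is beautiful by Lemma \ref{free}.

The fibres of the $p_i$ are simply connected. Their homology is torsion free and vanishes in odd degrees, and their $H_2$ is generated by a line. So the $C_i$ form a basis of $H_2(X,\Z)$, and $\alpha=\sum a_iL_i$.

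Let $q_i:X\to W_i$ be the quotient by the families $\cM_j$ with $j\ne i$, as in Lemma \ref{quot}. Then $b_2(W_i)=1$. The bundle $L_i$ is numerically trivial, hence trivial, on the rationally connected fibres of $q_i$. So $L_i=q_i^*A_i$, and $A_i$ is ample because $L_i\cdot C_i=1$. Since $A_i^{\dim W_i}\ge1$, a count of sections gives effective $\Q$-divisors of class $A_i$ with multiplicity at least $1-\varepsilon$ at $q_i(x)$, for every $\varepsilon>0$. Thus $\mu(L_i)\ge1$, and \eqref{sum} follows from Lemma \ref{mult}.
\end{proof}

\section{A proof of the pinching theorems}\label{main}

We keep the notation of Section \ref{fib}. The following observation will be used several times.
\begin{itemize}
\item[$(*)$] Suppose that $L_i$ is the pull-back, under a smooth surjection, of the ample generator of a rational homogeneous space $W$ of Picard number one. If $W$ is not a projective space, then $\mu(L_i)\ge2$.
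\end{itemize}
Indeed, such a $W$ has a tangent hyperplane at every point.

\subsection{Second Betti number two}

\begin{proposition}\label{two}
If $r=2$, then $X$ is a product of two projective spaces.
\end{proposition}

\begin{proof}
By \eqref{sum} we have $a_0+a_1<3$ and $\mu(L_0),\mu(L_1)<2$. The bundle $L_1$ is the pull-back of the ample generator of $Y_1$. So $Y_1=\P^l$ for some $l$, by $(*)$. Apply Lemma \ref{bundle} to $p_0$ over the line $p_0(C_1)$, and let $F$, $V_d$, $\mathcal V$ and $Z$ be as there. The sections defined by points of $Z$ have the same class as $C_1$.

We claim that $V=V_0$. If not, then $Z\ne F$. As $F$ is connected by chains of lines, some line of $F$ passes through a point $z\in Z$ and is not contained in $\P(V_0)$. Let $\Gamma$ be the section defined by $z$, and put $\cD=T_{X/Y_1}$. A suitable linear form on some $V_d$ with $d<0$ gives a homomorphism
$$\cD|_\Gamma\subset\mathcal V/\cO\longrightarrow\cO(d)$$
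which is nonzero on the tangent direction of this line. The line has degree $a_0<3$, so it belongs to a beautiful family of lines in the fibres of $p_0$. Theorem \ref{C} and Lemma \ref{berger}(1) give $b(a_0+a_1)\ge1$. This contradicts $b<1/3$, and the claim follows.

Hence $\cD$ has degree zero on $C_1$, that is, $-K_X\cdot C_1=l+1$. Let $F'$ be a fibre of the quotient $q_0:X\to W_0$ by $\cM_1$. It has Picard number one. Since $L_0$ is trivial on it, $L_1|_{F'}$ is ample, and $p_0|_{F'}$ is finite. So $\dim F'\le l$ and $-K_{F'}=(l+1)L_1|_{F'}$. By the Kobayashi--Ochiai theorem \cite{KO73}, $(F',L_1)=(\P^l,\cO(1))$. Thus $p_0|_{F'}$ is an isomorphism for every $F'$, and $X\cong\P^l\times W_0$ with $W_0\cong F$. Finally $F$ is a projective space, by $(*)$ applied to $L_0$.
\end{proof}

\subsection{Second Betti number one}

If $r=1$, then $X=G/P$, where $G=\Aut^0(X)$ is simple. Write $L=L_0$ and $a=a_0$. By \eqref{sum} and $(*)$,
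\begin{equation}\label{half}
\mu(L)<3,\qquad\text{and}\qquad 2a\le1/\delta\ \text{ unless }X\cong\P^n .
\end{equation}

\begin{proposition}\label{one}
If $r=1$, then $X$ is Hermitian symmetric of rank at most two, or $\IG(2,2k)$ with $k\ge3$, or $F_4/P_4$.
\end{proposition}

\begin{proof}
The bundle $L$ embeds $X$ in $\P(V)$, where the highest weight $\varpi$ of $V$ is fundamental. Let $-\varpi^*$ be the lowest weight. We may assume $x=[v]$ for a highest weight vector $v$. Let $\sigma\in V^*$ be the coordinate of the lowest weight vector. In the chart $Z\mapsto[\exp(Z)v]$ on the nilradical opposite to $P$, this section is $\sum_j\sigma(Z^jv)/j!$. The term of degree $j$ vanishes unless $\varpi+\varpi^*$ is a sum of $j$ positive roots. Since $\mu(L)<3$, we conclude that
\begin{equation}\label{roots}
\varpi+\varpi^*\ \text{ is a sum of at most two positive roots.}
\end{equation}
Let $\theta$ be the highest root. Then $\langle\varpi^*,\theta^\vee\rangle=\langle\varpi,\theta^\vee\rangle$, and $\langle\beta,\theta^\vee\rangle\le1$ for every root $\beta\ne\theta$.

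Suppose first that $\langle\varpi,\theta^\vee\rangle=1$. By the root tables, $X$ is then Hermitian symmetric, or $\IG(j,2k)$ with $2\le j<k$, or $F_4/P_4$. In the symmetric case $\varpi+\varpi^*$ is the sum of $\operatorname{rank}X$ strongly orthogonal noncompact positive roots. The noncompact simple root has coefficient at most one in any root, so \eqref{roots} gives $\operatorname{rank}X\le2$. For $\IG(j,2k)$ we have $\varpi+\varpi^*=2(\epsilon_1+\dots+\epsilon_j)$, while every root has $\ell^1$-norm two in the basis $\epsilon_i$. So $j=2$.

Suppose now that $\langle\varpi,\theta^\vee\rangle\ge2$. Then $G$ is not of type $A$ or $C$, so $\theta$ is a fundamental weight. Pairing \eqref{roots} with $\theta^\vee$ gives $\varpi+\varpi^*=2\theta$, and hence $\varpi=\theta$. Thus $X$ is an adjoint variety. It carries a contact form $\vartheta:T_X\to L$ whose kernel $\cD$ is an irreducible homogeneous bundle (see \cite{LM03}). The lines of $X$ form a beautiful family. They are tangent to $\cD$, since there is no nonzero map $\cO(2)\to\cO(1)$. By irreducibility, their tangent directions span $\cD$ at every point. For a line $\Gamma$, the nondegenerate form $d\vartheta:\Lambda^2\cD\to L$ gives a surjection
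$$\cD|_\Gamma\longrightarrow T_\Gamma^*\otimes L|_\Gamma=\cO(-1).$$
Theorem \ref{C} gives $2ab\ge1$. But $2a<3$ by \eqref{half}, and $b<1/3$. So this case does not occur.
\end{proof}

\begin{proof}[The proof of Theorem \ref{A} and Corollary \ref{cor}]
By compactness we may rescale the metric so that \eqref{pinch} holds with $1/3<\delta<1/2$. Theorem \ref{A} then follows from Lemma \ref{basis} and Propositions \ref{two} and \ref{one}. This gives $(1)\Rightarrow(3)$ in Corollary \ref{cor}. The symmetric metrics give $(3)\Rightarrow(2)$, and $(2)\Rightarrow(1)$ is trivial.
\end{proof}

\subsection{The two remaining families}

The manifolds $\IG(2,2k)$ and $F_4/P_4$ are smooth hyperplane sections of $\Gr(2,2k)$ and of the Cayley plane $E_6/P_1$ (see \cite{LM03}). We exclude them by applying a vanishing theorem on a plane.

\begin{lemma}\label{plane}
If $X=\IG(2,2k)$ with $k\ge3$, or $X=F_4/P_4$, then $X$ contains a linear plane $\Pi$ with $H^1(\Pi,T_X(-1)|_\Pi)\ne0$.
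\end{lemma}

\begin{proof}
Write $X=Y\cap\{\sigma=0\}$, where $Y\subset\P(V)$ is $\Gr(2,2k)$ or the Cayley plane. On a plane $\Pi\subset X$ there is an exact sequence
$$0\to T_X(-1)|_\Pi\to T_Y(-1)|_\Pi\xrightarrow{\ \sigma\ }\cO_\Pi\to0 .$$
By the Euler sequence, $H^0(\Pi,T_Y(-1)|_\Pi)$ is the intersection $W\subset V$ of the affine tangent spaces of $Y$ at the points of $\Pi$. It suffices to find $\Pi$ with $\sigma(W)=0$.

For $Y=\Gr(2,2k)$, take $\Pi=\P(\Lambda^2A)$, where $A$ is an isotropic subspace of dimension three. The affine tangent space at $S\subset A$ is $S\wedge\C^{2k}$. So $W=\Lambda^2A$, on which the symplectic form $\sigma$ vanishes.

For the Cayley plane, $V$ is the space of Hermitian $3\times3$ matrices over the complex octonions, $Y$ is defined by the vanishing of the adjugate $y^\#$, and $\sigma$ is the trace. The quaternionic matrices form a subspace $\Lambda^2(\C^2_1\oplus\C^2_2\oplus\C^2_3)$, which meets $Y$ in $\Gr(2,6)$. Here the off-diagonal $(i,j)$ entry is the component in $\C^2_i\otimes\C^2_j$. Choose nonzero vectors $e_i\in\C^2_i$. The three points $e_i\wedge e_j$ span a plane $\Pi\subset X$. We have $(y^\#)_{12}=y_{13}y_{32}-y_{33}y_{12}$. Linearizing at $e_1\wedge e_2$ shows that $z_{33}=0$ for $z\in W$. In the same way $z_{11}=z_{22}=0$, so $\sigma(W)=0$.
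\end{proof}

\begin{lemma}\label{nakano}
Assume \eqref{pinch} with $\delta<1/2$. If $u\in T_xX\otimes T_xX$ has rank at most two, then
$$\sum R_{i\bar jk\bar l}\,u^{ik}\,\overline{u^{jl}}\ge(4\delta-3)|u|^2 .$$
\end{lemma}

\begin{proof}
By the K\"ahler symmetries, the left side depends only on the symmetric part of $u$, which has rank at most four. By Takagi's factorization, this part is $\sum c_j\,e_j\otimes e_j$, with at most four terms, $e_j$ orthonormal and $c_j\ge0$. Its trace norm $c=\sum c_j$ is at most that of $u$, so $c^2\le2|u|^2$. By Lemma \ref{berger}(2), the left side equals
\begin{align*}
\sum_{i,j}c_ic_j\operatorname{Re}R(e_i,\bar e_j,e_i,\bar e_j)
&\ge2\delta\sum_jc_j^2-(2-2\delta)\sum_{i\ne j}c_ic_j\\
&=2\sum_jc_j^2-(2-2\delta)c^2\ \ge\ \Big(2\delta-\frac32\Big)c^2 .
\end{align*}
Since $2\delta-3/2<0$, the claim follows.
\end{proof}

\begin{proof}[The proof of Theorem \ref{B}]
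Rescale so that \eqref{pinch} holds with $3/8<\delta<1/2$. If $X$ is not in \eqref{list}, then by Theorem \ref{A} it contains a plane $\Pi$ as in Lemma \ref{plane}. Give $\cO_\Pi(2)$ a metric with curvature form $(2/a)\,\omega|_\Pi$. By \eqref{half} we have $2/a\ge4\delta$. By Lemma \ref{nakano}, the Nakano curvature form of $E=T_X|_\Pi\otimes\cO_\Pi(2)$ is then at least $(8\delta-3)|u|^2$, which is positive. Nakano's vanishing theorem (\cite[Chapter VII]{Dem}) gives
$$H^1(\Pi,T_X(-1)|_\Pi)=H^1(\Pi,K_\Pi\otimes E)=0 .$$
This contradicts Lemma \ref{plane}.
\end{proof}

\section{Further questions}\label{open}

To find the exact threshold in dimensions $7,11,15,\dots$, one has to answer the following question.

\begin{question}
Does $\IG(2,2k)$ with $k\ge3$, or $F_4/P_4$, admit a $\delta$-pinched K\"ahler metric with $1/3<\delta\le3/8$?
\end{question}

Our estimates for degrees compare the curvature at different points, so they need global pinching. In particular we do not address the conjecture of Yang and Zheng \cite{YZ19} that a threefold with pointwise pinching constant greater than $1/4$ is Hermitian symmetric.

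\begin{question}
Does Theorem \ref{A} hold if one only assumes that $\min H>\frac13\max H>0$ at each point?
\end{question}

\begin{thebibliography}{BCD07}

\bibitem[Ber60]{Ber60} M. Berger, \emph{Pincement riemannien et pincement holomorphe}, Ann. Scuola Norm. Sup. Pisa \textbf{14} (1960), 151--159.

\bibitem[BG65]{BG65} R. L. Bishop and S. I. Goldberg, \emph{On the second cohomology group of a Kaehler manifold of positive curvature}, Proc. Amer. Math. Soc. \textbf{16} (1965), 119--122.

\bibitem[Blo13]{Blo13} Z. B\l ocki, \emph{Suita conjecture and the Ohsawa--Takegoshi extension theorem}, Invent. Math. \textbf{193} (2013), 149--158.

\bibitem[BCD07]{BCD07} L. Bonavero, C. Casagrande and S. Druel, \emph{On covering and quasi-unsplit families of curves}, J. Eur. Math. Soc. \textbf{9} (2007), 45--57.

\bibitem[Bot57]{Bot57} R. Bott, \emph{Homogeneous vector bundles}, Ann. of Math. \textbf{66} (1957), 203--248.

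\bibitem[CY17]{CY17} X. Cao and B. Yang, \emph{A note on the almost one half holomorphic pinching}, arXiv:1709.02527.

\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book.

\bibitem[Gro57]{Gro57} A. Grothendieck, \emph{Sur la classification des fibr\'es holomorphes sur la sph\`ere de Riemann}, Amer. J. Math. \textbf{79} (1957), 121--138.

\bibitem[GZ15]{GZ15} Q. Guan and X. Zhou, \emph{A solution of an $L^2$ extension problem with an optimal estimate and applications}, Ann. of Math. \textbf{181} (2015), 1139--1208.

\bibitem[JL26]{JL26} T. Jiang and J. Li, \emph{Homogeneity of convex rationally connected varieties}, arXiv:2612.40929.

\bibitem[KW20]{KW20} A. Kanemitsu and K. Watanabe, \emph{Projective varieties with nef tangent bundle in positive characteristic}, arXiv:2012.09419.

\bibitem[KO73]{KO73} S. Kobayashi and T. Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. \textbf{13} (1973), 31--47.

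\bibitem[Kol96]{Kol96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[LM03]{LM03} J. M. Landsberg and L. Manivel, \emph{On the projective geometry of rational homogeneous varieties}, Comment. Math. Helv. \textbf{78} (2003), 65--100.

\bibitem[Liu16]{Liu16} G. Liu, \emph{Three-circle theorem and dimension estimate for holomorphic functions on K\"ahler manifolds}, Duke Math. J. \textbf{165} (2016), 2899--2919.

\bibitem[Mok88]{Mok88} N. Mok, \emph{The uniformization theorem for compact K\"ahler manifolds of nonnegative holomorphic bisectional curvature}, J. Differential Geom. \textbf{27} (1988), 179--214.

\bibitem[Mor82]{Mor82} S. Mori, \emph{Threefolds whose canonical bundles are not numerically effective}, Ann. of Math. \textbf{116} (1982), 133--176.

\bibitem[OT87]{OT87} T. Ohsawa and K. Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. \textbf{195} (1987), 197--204.

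\bibitem[Tsu57]{Tsu57} Y. Tsukamoto, \emph{On K\"ahlerian manifolds with positive holomorphic sectional curvature}, Proc. Japan Acad. \textbf{33} (1957), 333--335.

\bibitem[Wan26]{Wan26} X. Wang, \emph{Negative normal degree and holomorphic sectional curvature pinching}, arXiv:2611.12194.

\bibitem[Yan18]{Yan18} X. Yang, \emph{RC-positivity, rational connectedness and Yau's conjecture}, Camb. J. Math. \textbf{6} (2018), 183--212.

\bibitem[YZ19]{YZ19} B. Yang and F. Zheng, \emph{Hirzebruch manifolds and positive holomorphic sectional curvature}, Ann. Inst. Fourier \textbf{69} (2019); section numbers refer to arXiv:1611.06571.

\bibitem[Zha26]{Zha26} S. Zhang, \emph{Positive holomorphic sectional curvature on rational surfaces}, arXiv:2606.23333.

\end{thebibliography}

\end{document}
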